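\documentclass[12pt]{amsart}
\usepackage{amssymb}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\id}{id}
\newcommand{\R}{\mathbb R}
\newcommand{\sm}{\setminus}
\renewcommand{\phi}{\varphi}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dff}[thm]{Definition}
\numberwithin{equation}{section}

\title{Flat bundles over surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By the Milnor--Wood inequality, only finitely many oriented circle bundles over a given closed surface are flat. We show that no other closed orientable fibre $M$ is subject to such a restriction: every bundle with structure group $\Diff(M)_0$ over a closed oriented surface of genus at least two is flat. The bound on the genus is sharp. If $\dim M\ge3$, the same holds for every smooth bundle whose monodromy is trivial along one nonseparating simple closed curve. The proof shows that a generic isotopy of such a manifold is a single commutator.
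\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed connected $C^\infty$ manifold of dimension $n$, and let $\Sigma_g$ be the closed oriented surface of genus $g$. A smooth bundle $E\to\Sigma_g$ with fibre $M$ is \emph{flat} if it admits a foliation complementary to the fibres. Equivalently, $E$ is the suspension of a homomorphism $\pi_1(\Sigma_g)\to\Diff(M)$. Flat or not, $E$ has a monodromy $\pi_1(\Sigma_g)\to\pi_0\Diff(M)$, which is trivial exactly when the structure group reduces to the identity component $\Diff(M)_0$. We prove the following theorem.

\begin{thm}
Let $n\ge3$ and $g\ge2$. A smooth bundle over $\Sigma_g$ with fibre $M$ is flat whenever its monodromy is trivial along some nonseparating simple closed curve.
\end{thm}

The first part of the next statement solves the flatness problem for connected structure groups and these fibres in every genus $g\ge2$.

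\begin{cor}
\begin{enumerate}
\item If $n\ge3$, or if $M$ is an orientable surface, then every bundle over $\Sigma_g$, $g\ge2$, with structure group $\Diff(M)_0$ is flat.
\item If $n\ge3$, then every smooth bundle over $\Sigma_g$, $g\ge1$, becomes flat after one fibre sum with the trivial bundle over the torus.
\end{enumerate}
\end{cor}

The genus cannot be lowered. Over the sphere only the trivial bundle is flat, and for $M=N\times S^1$ there are nonflat bundles over the torus with trivial monodromy (Proposition 7.1).

Deciding which bundles over a surface are flat is a classical problem, surveyed in \cite{MT}. For oriented circle bundles and $g\ge1$ the answer is the inequality $|e|\le2g-2$ of Milnor \cite{Mi} and Wood \cite{Wo}. For a general fibre, Thurston's perfectness theorem \cite{Th} implies that a bundle becomes flat after sufficiently many fibre sums with trivial bundles, but gives no bound on their number; see \cite{KM} for surface fibres. Mann \cite{Ma} constructed flat topological bundles over $\Sigma_3$, with Seifert fibred three-manifolds as fibres, whose Euler numbers are arbitrary. Monod and Nariman \cite{MN} showed that the Euler class of flat $S^3$-bundles is unbounded.

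Bounds on the genus are tied to bounds on the commutator length. Such bounds for $\Diff(M)_0$ were found by Burago, Ivanov and Polterovich \cite{BIP} and by Tsuboi \cite{T1,T2}. In the form recorded in \cite{FRY}, four commutators suffice if $n$ is odd, and three if $n$ is even and there are no handles of middle index. For other manifolds of even dimension $n\ge6$ the bound depends on a triangulation, and these papers leave dimension four open. For orientable surfaces of positive genus there is no bound \cite{BHW}. Whether one commutator may suffice is asked in \cite[Section 7]{NY}.

Let $G$ be the universal covering group of $\Diff(M)_0$. We call a diffeomorphism, or an element of $G$ lying over it, \emph{tame} if it has at most countably many periodic points. Tame elements form a residual set. Theorem 1.1 is a consequence of the following result.

\begin{thm}
Let $n\ge3$ and let $f\in G$ be tame. Then $f=bab^{-1}a^{-1}$, where $a\in G$ and $b\in\Diff(M)$ can be chosen in any prescribed isotopy class.
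\end{thm}

\begin{cor}
If $n\ge3$, a generic element of $\Diff(M)_0$ or of $G$ is a commutator, and every element is a product of two commutators. For $M=N\times S^1$ the commutator width of $G$ is exactly two.
\end{cor}

The method comes from Rybicki's proof that contactomorphism groups are perfect \cite{Ry}, which develops that of Mather \cite{Mat}. There a transformation is fragmented, rescaled by a homothety and rolled up along a translation. The point is that two perturbations of the translation with the same rolled-up image are conjugate \cite[Lemmas 8.3 and 8.4]{Ry}. Each use of this fact costs a commutator. We roll up along the given element $f$ itself. This merely replaces $f$ by a conjugate, and so costs nothing.

As in Tsuboi's work on homeomorphisms of spheres \cite{T3}, we look for $a$ such that $fa$ is conjugate to $a$. A fragmentation makes $a$ trivial near a spine of $M$, and $fa$ trivial near the dual spine. A gradient flow, playing the part of the homothety, lets us implant in each of these two elements a copy of the other. The enlarged elements are conjugate, and the implants are then cancelled by rolling them up along $f$. In even dimensions one of the spines cannot be disjoined from its image. A second fragmentation splits the corresponding implant into two factors, which are moved by $f$ in opposite directions.

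We do not decide whether bundles with arbitrary monodromy are flat; see Section 8.

\section{The group of isotopies}

All maps are of class $C^\infty$. An element $f\in G$ is an isotopy $\{f_u\}_{0\le u\le1}$ with $f_0=\id$, taken up to homotopy with fixed ends. It acts on $M$ through $f_1$. The group $\Diff(M)$ acts on $G$ by conjugation, and this action extends the inner action of $G$. Thus $[b,a]=bab^{-1}a^{-1}\in G$ is defined for $a\in G$ and $b$ in $G$ or in $\Diff(M)$.

For an open set $U$ let $G_U\subset G$ consist of the classes of isotopies with compact support in $U$. For a closed set $A$ put $G(A)=G_{M\sm A}$. We have $bG_Ub^{-1}=G_{bU}$, and $G_U$ commutes with $G_V$ if $U\cap V=\emptyset$. Thurston proved that the universal covering group of $\Diff_c^\infty(U)_0$ is perfect for every manifold $U$ (\cite{Th}, \cite[Chapter 2]{Ba}). Therefore we have

\begin{thm}[Thurston]
For every open $U\subset M$ the group $G_U$ is perfect.
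\end{thm}

\begin{lem}
Let $A,B$ be closed subsets of an open set $X\subset M$, and let $f$ be an isotopy with compact support in $X$. If $f_uA\cap B=\emptyset$ for all $u$, then $f\in G_{X\sm B}\,G_{X\sm A}$.
\end{lem}

\begin{proof}
Multiply the generating vector field by a function equal to $1$ near the track of $A$ and to $0$ near $B$. The resulting isotopy $k_u$ is supported off $B$, and $k_u^{-1}f_u$ is supported off $A$.
\end{proof}

A \emph{complex} in $X$ is a closed subset partitioned into finitely many submanifolds, called strata, such that the frontier of each stratum lies in the strata of smaller dimension. Near a point of a stratum of top dimension a complex is a submanifold. Transversality of complexes is understood stratum by stratum. We use the multijet transversality theorem in its usual form \cite{GG}.

\begin{lem}
\begin{enumerate}
\item Let $w$ be a nontrivial reduced word in $k$ letters. Then $w(s_1,\dots,s_k)$ is tame for a residual set of $(s_1,\dots,s_k)\in\Diff(M)^k$.
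\item Let $f$ be tame and let $A$ be a compact complex with $2\dim A\le n$. For a dense set of $\theta\in\Diff(M)$ the complex $A'=\theta A$ has the following property. If $2\dim A<n$, the sets $f^iA'$, $i\in\mathbb Z$, are pairwise disjoint. If $2\dim A=n$, then $A'\cap f^{-1}A'$ and $A'\cap fA'$ are disjoint finite subsets of the top strata of $A'$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $x$ be a fixed point of $w(s)^j$, $j\ge1$, and follow the reduced form of $w^j$ from $x$. The points visited and the steps $v\mapsto s_i(v)$ used form a finite connected labelled graph, with $V$ vertices and $E$ edges. It contains a nontrivial closed path without backtracking, so $E\ge V$. Edges with the same label have distinct origins, so the values of the $s_i$ along the edges can be perturbed independently. By transversality, for a residual set of $s$ the realizations of a given labelled graph by distinct points of $M$ form a manifold of dimension $n(V-E)\le0$. There are countably many graphs.

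(2) For generic $\theta$ the set $\theta A$ contains no periodic point. A relation $f^i\theta x=\theta y$, with $i\ne0$ and $x,y\in A$, then involves distinct points $x,y$. The assertions follow from transversality for pairs and triples of points, by counting dimensions.
\end{proof}

\section{Rolling-up isotopies}

The first lemma is a finite form of the rolling-up principle of \cite{Mat} and \cite[Lemma 8.3]{Ry}. In this form it appears in \cite[Section 2]{BIP}.

\begin{lem}
Let $t\in G$, and let $W$ be an open set such that $W,tW,\dots,t^NW$ are pairwise disjoint. Let $u_0,\dots,u_N\in G_W$ satisfy $u_N\cdots u_0=1$, and put $u=\prod_i t^iu_it^{-i}$. Then $u=[g,t]$ for some $g\in G_{W\cup\dots\cup t^NW}$. In particular $ut$ and $tu$ are conjugate to $t$.
\end{lem}

\begin{proof}
Take $g=\prod_{i=0}^{N-1}t^i(u_i\cdots u_0)t^{-i}$ and compute $g\cdot tg^{-1}t^{-1}$ on each $t^iW$.
\end{proof}

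\begin{dff}
A \emph{ladder} in an open set $U$ consists of open sets $W\subset W'\subset U$ and elements $t\in G_{W'}$, $t'\in G_U$ such that the sets $t^iW$, $i\ge0$, are pairwise disjoint and $t'W'\cap W'=\emptyset$. Given a ladder, we put
\[
(\phi_1,\phi_2,\phi_3,\phi_4)=(t,\,t',\,t',\,t'^{-1}).
\]
\end{dff}

The next lemma is a variant of the displacement argument of \cite{BIP,T1}. What matters for us is that the $\phi_i$ do not depend on $x$.

\begin{lem}
Given a ladder in $U$, every $x\in G_W$ can be written as $x=[g_1,\phi_1]\cdots[g_4,\phi_4]$ with $g_i\in G_U$.
\end{lem}

\begin{proof}
By Theorem 2.1, $x=[a_1,b_1]\cdots[a_N,b_N]$ with $a_i,b_i\in G_W$. Put
\[
\alpha=\prod_{i=1}^Nt^ia_it^{-i},\qquad \beta=\prod_{i=1}^Nt^ib_it^{-i}.
\]
These elements lie in $G_{W'}$. Lemma 3.1, with $u_0=x$ and $u_i=[a_i,b_i]^{-1}$, gives $x=[g_1,t][\alpha,\beta]$. Since $t'G_{W'}t'^{-1}$ commutes with $G_{W'}$, we have
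\[
[\alpha,\beta]=[\alpha,t'][\beta,t'][t',\beta\alpha].
\]
Finally, $[t',\beta\alpha]=[t'\beta\alpha,t'^{-1}]$.
\end{proof}

We can now remove an error term by rolling it up along $f$.

\begin{prop}
Let $f\in G$, and let $U$ be an open set containing a ladder and such that $U,fU,\dots,f^8U$ are pairwise disjoint. Put
\[
T=\bigcup_{i=0}^4f^{2i}U,\qquad \phi=\prod_{i=1}^4f^{2i}\phi_if^{-2i}.
\]
Let $c,g\in G(\overline T)$, $b\in\Diff(M)$ and $a=c\phi$. If
\begin{equation}
gfg^{-1}\,a=b\,(ax)\,b^{-1}\quad\text{for some }x\in G_W,
\end{equation}
then $f=[b',a']$ with $a'\in G$ and $b'$ isotopic to $b$.
\end{prop}

\begin{proof}
Write $x^{-1}=[g_1,\phi_1]\cdots[g_4,\phi_4]$ by Lemma 3.3, and put
\[
k=\prod_{i=1}^4f^{2i}g_if^{-2i},\qquad y=x\,[k,\phi]\in G_T .
\]
The element $c$ commutes with $x$, $k$ and $\phi$, and $x$ commutes with $k$ and $\phi$. Hence $ya=k(ax)k^{-1}$.

Apply Lemma 3.1 to $t=f$, with $u_0=x^{-1}$, $u_{2i}=[g_i,\phi_i]^{-1}$ for $1\le i\le4$, and $u_j=1$ for odd $j$. It shows that $fy^{-1}$ is conjugate to $f$. As $g$ commutes with $y$, (3.1) gives
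\[
g(fy^{-1})g^{-1}=(gfg^{-1}a)(ya)^{-1}=[\,bk^{-1},\,k(ax)k^{-1}].
\]
Conjugating this commutator by an element of $G$ does not change the isotopy class of its first entry.
\end{proof}

\section{Shifting supports}

Let $n\ge3$, and put $p=\lfloor(n-1)/2\rfloor$ and $q=n-1-p$. Thus $p=q$ if $n$ is odd, while $p=m-1$ and $q=m$ if $n=2m$.

\begin{lem}
There are disjoint compact complexes $K,L$ of dimensions at most $p,q$, a flow $\Phi_s$ preserving both, closed subsets $B_1,B_2$ of $M\sm K$, and open subsets $e_1,e_2$ of $L$, with the following properties.
\begin{enumerate}
\item For all large $s$, $\Phi_s$ carries a given compact subset of $M\sm K$ into a given neighbourhood of $L$, and $\Phi_{-s}$ carries a given compact subset of $M\sm L$ into a given neighbourhood of $K$.
\item For all large $s$, $\Phi_s$ carries a given compact subset of $M\sm(K\cup B_i)$ into a given neighbourhood of $L\sm e_i$.
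\item If $n$ is odd, the $B_i$ and $e_i$ are empty. If $n=2m$, then $B_1,B_2$ are disjoint $m$-dimensional submanifolds, the $m$-dimensional strata of $L$ are connected, and each of them meets both $e_1$ and $e_2$.
\end{enumerate}
\end{lem}

\begin{proof}
Take a self-indexing Morse function with a Morse--Smale gradient that is standard in Morse charts, and let $\Phi$ be the ascending flow. Let $K$ be the union of the descending manifolds of the critical points of index at most $p$. Let $L$ be the union of the ascending manifolds of the other critical points. These manifolds are the strata. The sets $K,L$ form a repeller--attractor pair, which is (1). This finishes the proof for odd $n$.

Let $n=2m$. At a critical point of index $m$ the function is $m+|x|^2-|y|^2$, and $L=\{y=0\}$. Near $x=0$ replace $|x|^2$ by a $C^0$-close function having exactly three critical points: two minima $s_1,s_2$ on the same level, and a saddle. Damp this change slowly in $|y|$, so that the $y$-component of the gradient remains a negative multiple of $y$. Make the same change at every critical point of index $m$, and let $\Phi$ be the new gradient flow. All new critical points lie on the invariant sets $\{y=0\}$. Hence the repeller $K$ and the attractor $L$ are unchanged, and we keep their old stratifications.

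Let $e_i$ be the union of the ascending manifolds of the points $s_i$, and $B_i$ the union of their descending manifolds. The only critical points below the level of the $s_i$ are those in $K$. Therefore $B_i$ is closed in $M\sm K$, and $K\cup B_i$, $L\sm e_i$ form a repeller--attractor pair. This gives (2) and (3).
\end{proof}

\begin{lem}
Every neighbourhood $U$ of $K$ contains a ladder with $K\subset W$.
\end{lem}

\begin{proof}
Put $\Omega=M\sm L$. Since $2p<n$, there are $\eta\in G_\Omega$ and a compact neighbourhood $N\subset\Omega$ of $K$ with $\eta N\cap N=\emptyset$. By cutting off the flow we see that every compact subset of $\Omega$ is carried into $N$ by an element of $G_\Omega$. So there is $t_0\in G_\Omega$ with $t_0(N\cup\eta N)\subset\eta N$, and then $t_0^iN\cap N=\emptyset$ for $i\ge1$. After conjugation, every compact $C\subset\Omega$ has pairwise disjoint iterates under some element of $G_\Omega$.

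Apply this to the closure of a relatively compact neighbourhood $W\subset\Omega$ of $K$ to obtain $t$. Apply it again to the closure of a relatively compact open $W'\subset\Omega$ containing $W$ and the support of $t$, to obtain $t'$. The resulting ladder lies in a compact subset of $\Omega$. Conjugation by $\Phi_{-s}$, for large $s$, moves it into $U$ and preserves $K$.
\end{proof}

\section{Two kinds of fragmentations}

In this section $X$ is an open subset of $M$, and all isotopies have compact support in $X$. For $A$ closed in $X$ we write $H_A=G_{X\sm A}$.

The first fragmentation removes the isolated crossings of two complexes. The idea goes back to \cite{BIP,T1}. We need the correcting factor to avoid a third complex.

\begin{lem}
Let $A$ be a compact complex, and let $B,R$ be disjoint complexes in $X$. Assume that
\[
A\cap B=\emptyset,\qquad \dim A+\dim B\le n-1,\qquad \dim R\le n-2 .
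\]
If $f\in G_X$ and $fA$ misses $B\cup R$, then $f\in H_RH_BH_A$.
\end{lem}

\begin{proof}
Represent $f$ by an isotopy such that $f_uA$ meets $B$ for only finitely many $u$, each time in a single point of the top strata, at which the track of $A$ is transverse to $B$. We argue by induction on the number of these crossings. If there are none, Lemma 2.2 applies.

Let $u_*$ be the time of the last crossing. Near the crossing point there is a chart in which, for $u$ near $u_*$,
\[
f_uA=\R^{\dim A}\times0\times\{u-u_*\},\qquad B=0\times\R^{\dim B}\times0 .
\]
For small $\varepsilon>0$ put $u_\pm=u_*\pm\varepsilon$ and $\tau=0\times0\times[-\varepsilon,\varepsilon]$. By Lemma 2.2, $f=kf_{u_+}j$ with $k\in H_B$ and $j\in H_A$. The complex $k^{-1}R$ misses $B\cup f_{u_+}A$ and has codimension at least two. So an isotopy supported off $B\cup f_{u_+}A$ moves $\tau$ off $k^{-1}R$. Absorbing this isotopy into $k$ and $j$, we may assume that $k\tau\cap R=\emptyset$.

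Let $\beta_v$ be the flow of a vector field parallel to the last axis, pointing down with unit speed near $\tau$, and supported so close to $\tau$ that $k\beta_vk^{-1}\in H_R$. The set $\beta_{u-u_-}f_uA$, for $u_-\le u\le u_+$, could meet $B$ only on the last axis. Its only point on that axis stays at height $-\varepsilon$. Therefore
\[
f'=(k\beta_{2\varepsilon}k^{-1})f=k\,\beta_{2\varepsilon}f_{u_+}\,j
\]
is represented by an isotopy with one crossing fewer. Since $f'A$ misses $B\cup R$, induction completes the proof.
\end{proof}

The second fragmentation concerns the middle dimension, where intersections cannot be removed. Its proof uses the classical device of making all finger moves before all Whitney moves (cf.\ \cite{FQ}). No Whitney disc has to be constructed, so dimension four is allowed.

\begin{lem}
Let $n=2m\ge4$. Let $B,R$ be disjoint $m$-dimensional submanifolds, closed in $X$, and let $A\subset X$ be a compact complex of dimension at most $m$. If $f\in G_X$, and both $A$ and $fA$ are transverse to $B$ and to $R$, then
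\[
f\in H_RH_BH_RH_A .
\]
\end{lem}

\begin{proof}
Let $A_0$ be the union of the strata of $A$ of dimension less than $m$. Apply Lemma 5.1 to $A_0$. After multiplying $f$ on the left by an element of $H_R$, we may assume that $f_uA_0$ never meets $B$. A further small multiplication, supported near $B$, restores the transversality of $fA$ to $B$. Transversality to $R$ is not affected.

Call $g\in G_X$ \emph{regular} if $gA$ is transverse to $B$. Write $g\approx g'$ if an isotopy joins $g$ to $g'$ through regular elements. Isotopies said to preserve $A$ are understood to be stationary near $A_0$. If $k$ preserves $B$ and $j$ preserves $A$ at all times, then $kgj\approx g$ for regular $g$.

\smallskip
\emph{Step 1. If $g\approx g'$, then $g'=kgj$ with $k,j$ as just described. If moreover $gA$ is transverse to $R$, then $g'\in H_RH_BH_R\,g\,H_A$.}

Let $g_u$ be a path of regular elements, generated by the vector fields $Y_u$. The points of $g_uA\cap B$ form smooth curves $y_i(u)$. Put $x_i(u)=g_u^{-1}y_i(u)\in A$. By transversality and a partition of unity we can write $Y_u=Y'_u+Y''_u+Y'''_u$, where
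\begin{itemize}
\item $Y'_u$ is tangent to $B$;
\item $Y''_u$ is tangent to $g_uA$ and supported near the points $y_i(u)$;
\item $Y'''_u$ vanishes near $g_uA$.
\end{itemize}
Let $k_u$ be the flow of $Y'_u$, and put $j_u=g^{-1}k_u^{-1}g_u$. Then $j_u^{-1}$ is the flow of $-g_u^*(Y''_u+Y'''_u)$, so $j_u$ preserves $A$. This proves the first assertion.

For the second, note that $A\cap g^{-1}R$ is finite and contains no $x_i(0)$. Since $m\ge2$, we can make the curves $x_i(u)$ avoid this set by composing $g_u$ with a small isotopy supported near $B$. This changes $g'$ by a left factor in $H_R$. Let $j'^{-1}_u$ be the flow of $-g_u^*Y''_u$. If the support of $Y''_u$ is small enough, then $gj'g^{-1}\in H_R$. As $j'_u=j_u$ near $A$, we have $j\in j'H_A$. Finally, $k\in H_RH_B$ by Lemma 2.2.

\smallskip
\emph{Step 2. Births and deaths.}

After a small perturbation with fixed ends, $f_u$ is regular except at finitely many times $u_*$, at each of which one pair of intersection points is born or dies. Near such a fold there is a chart $(s,t,x,y)\in\R\times\R\times\R^{m-1}\times\R^{m-1}$, depending smoothly on $u$, in which
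\[
B=\{t=0,\ y=0\},\qquad f_uA=\{x=0,\ t=s^2\pm(u-u_*)\}.
\]
An isotopy preserving $B$ removes the dependence of the chart on $u$. A cut-off of the translation along the $t$-axis then compensates for the motion of the parabola. It follows that $1$ and $f$ are linked by a finite chain of equivalences $\approx$ and of moves $g\mapsto\delta g$ of the following kind.

In such a chart $gA=\{x=0,\ t=s^2+\varepsilon\}$ with $\varepsilon\ne0$. The isotopy $\delta$ is supported in the chart and changes only $t$. In the plane $\Pi=\{x=y=0\}$ it turns the parabola into the graph of an even function, with positive derivative for $s>0$, whose value at $0$ has the sign opposite to that of $\varepsilon$. The move is a \emph{birth} if $\varepsilon>0$ and a \emph{death} if $\varepsilon<0$.

Under isotopies changing only $t$, all intersections with $B$ in the chart stay in $\Pi$, and regularity means that the graph in $\Pi$ has only simple zeros. The diffeomorphisms changing only $t$ form a convex set, and so do the functions just described. Consequently:
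\begin{itemize}
\item[(a)] The class of $\delta g$ under $\approx$ does not depend on the choice of $\delta$, and $\delta$ may be supported in any neighbourhood of a fixed compact disc $\Pi_0\subset\Pi$.
\item[(b)] For a birth, $\delta$ may be supported in any neighbourhood of a segment $\tau$ of the $t$-axis running from the vertex of the graph to just below $B$.
\item[(c)] After a death there is such a segment $\tau$, and an isotopy $\delta'$ supported in any given neighbourhood of it, with $\delta'\delta g\approx g$. This equivalence is realized inside the supports of $\delta$ and $\delta'$.
\end{itemize}

\smallskip
\emph{Step 3. Postponing the deaths.}

Say that a regular $g$ has property $(*)$ if there is a finite union $\Gamma$ of disjoint arcs such that:
\begin{itemize}
\item $\Gamma$ meets $B\cup gA$ in finitely many points, none of them in $gA_0$ or in $B\cap gA$;
\item for every neighbourhood $N$ of $\Gamma$ there are $\beta\in G_N$ and $h\in H_R$ with $\beta g\approx h$.
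\end{itemize}
The identity has $(*)$ with $\Gamma=\emptyset$. If $g'=kgj$ as in Step 1, then $(k\beta k^{-1})g'=k\beta gj\approx\beta g$. So $(*)$ passes from $g$ to $g'$, with $\Gamma$ replaced by $k\Gamma$. For the same reason, $\Gamma$ may be moved by any isotopy preserving $B$ and $gA$.

Consider a move $g\mapsto\delta g$, where $g$ has $(*)$. The disc $\Pi_0$ meets $B$ and $gA$ in curves. As $m\ge2$ and $n\ge4$, general position lets us move $\Gamma$ off $\Pi_0$. By (a) we may take $\delta$ supported off $\Gamma$. We then consider only $N$ disjoint from the support of $\delta$ and from $\Pi_0$.

If the move is a death, (c) gives $(\beta\delta')\delta g\approx\beta g\approx h$. Thus $\delta g$ has $(*)$ with the arcs $\Gamma\cup\tau$.

If the move is a birth, write $\beta g=khj$ by Step 1. The submanifold $kR$ misses $B$, and it meets $\beta gA=khA$ in finitely many points. After changing $k$ by an isotopy preserving $B$ and $\beta gA$, and adjusting $j$, we may assume that $\tau\cap kR=\emptyset$. By (b), the birth can be performed on $\beta g$ by an isotopy $\delta'$ supported off $kR$. Then
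\[
\beta\delta g=\delta\beta g\approx\delta'\beta g=k\,(k^{-1}\delta'k)\,h\,j\approx(k^{-1}\delta'k)\,h\in H_R .
\]
Thus $\delta g$ has $(*)$ with the same arcs $\Gamma$.

We conclude that $f$ has $(*)$. Since $fA\cap R$ is finite and $B\cap R=\emptyset$, we can move $\Gamma$ off $R$. This gives $\beta,h\in H_R$ with $h\approx\beta f$. The complex $hA$ is transverse to $R$, so Step 1 yields $\beta f\in H_RH_BH_R\,h\,H_A$, and the lemma follows.
\end{proof}

\section{Proof of Theorem 1.3}

Let $f\in G$ be tame, and fix an isotopy class in $\Diff(M)$. We verify the hypothesis of Proposition 3.4 in four steps, using the notation of Lemma 4.1.

\smallskip
\emph{Step 1. The first fragmentation.}
By Lemma 2.3(2) there is $\theta$ in the given class such that the iterates $f^iP$ of $P=\theta^{-1}K$ are pairwise disjoint. Put
\[
A=P\cup f^2P\cup f^4P\cup f^6P\cup f^8P,
\]
so that $fA\cap A=\emptyset$. Since $p+q<n$, a small isotopy moves $L$ to a complex $L'$ missing $A\cup fA$. Lemma 5.1, with $X=M$, $B=L'$ and $R=A$, gives $f=hkj$ with $h,j\in G(A)$ and $k\in G(L')$. For $c=(hj)^{-1}$ we get $fc=hkh^{-1}\in G(hL')$.

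This last property survives a small perturbation of $hL'$. Hence there is a complex $Q=\gamma L$, with $\gamma\in\Diff(M)_0$, such that
\begin{equation}
c\in G(A),\qquad fc\in G(Q),\qquad Q\cap(A\cup fA)=\emptyset,
\end{equation}
and such that $Q$ satisfies the conclusion of Lemma 2.3(2).

\smallskip
\emph{Step 2. The self-intersections of $Q$.}
Put $S_1=Q\cap f^{-1}Q$ and $S_2=Q\cap fQ$. If $n$ is odd, these sets are empty. If $n=2m$, they are disjoint finite subsets of the $m$-dimensional strata. As $m\ge2$, an isotopy preserving $L$ can move finitely many points of such a stratum to arbitrary distinct positions in it. So we may change $\gamma$, without changing $Q$, to arrange that $S_i\subset\gamma e_i$. In both cases the compact sets $Q_i=\gamma(L\sm e_i)$ satisfy
\begin{equation}
fQ_1\cap Q=\emptyset,\qquad f^{-1}Q_2\cap Q=\emptyset .
\end{equation}

\smallskip
\emph{Step 3. The second fragmentation.}
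We claim that, keeping $P$ and (6.1), we can modify $c$, and modify $\theta$ within its isotopy class, so that
\begin{equation}
c=c_1c_2,\qquad c_i\in G(P\cup\theta^{-1}B_i),\qquad (A\sm P)\cap\theta^{-1}B_2=\emptyset .
\end{equation}
If $n$ is odd, take $c_1=c$ and $c_2=1$.

Let $n=2m$. Put $X=M\sm P$ and $A'=Q\cup(A\sm P)$. After composing $\theta$ with a small isotopy supported in $X$, the submanifolds $B=\theta^{-1}B_1$ and $R=\theta^{-1}B_2$ are transverse to $A'$ and to $cA'$. In particular they miss $A\sm P$, which has dimension less than $m$. Lemma 5.2 gives
\[
c=h_1kh_2j,\qquad h_1,h_2\in G_{X\sm R},\quad k\in G_{X\sm B},\quad j\in G_{X\sm A'} .
\]
Replace $c$ by $cj^{-1}$. This preserves (6.1), because $j\in G(A\cup Q)$. Replace $\theta$ by $\theta h_1^{-1}$. This preserves $P$ and $R$, and changes $B$ to $h_1B$. Now (6.3) holds with $c_1=h_1kh_1^{-1}$ and $c_2=h_1h_2$.

\smallskip
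\emph{Step 4. The commutator.}
By (6.1)--(6.3) we can choose an open neighbourhood $V$ of $Q$, open neighbourhoods $V_i\subset V$ of $Q_i$, and an open neighbourhood $U$ of $P$, so small that the following conditions hold, where $T=\bigcup_{i=0}^4f^{2i}U$.
\begin{enumerate}
\item The sets $fV_1$ and $f^{-1}V_2$ miss $V$.
\item The sets $U,fU,\dots,f^8U$ are pairwise disjoint, and $\overline T$ misses $V\cup f^{-1}V$.
\item We have $c\in G(\overline T)$ and $fc\in G(\overline V)$.
\item The sets $f^{2i}U$, $1\le i\le4$, miss $P\cup\theta^{-1}B_2$.
\end{enumerate}
By Lemma 4.2, transported by $\theta^{-1}$, there is a ladder in $U$ with $P\subset W$. Define $\phi$ as in Proposition 3.4, and put $a=c\phi=c_1(c_2\phi)$. By (4), we have $c_2\phi\in G(P\cup\theta^{-1}B_2)$.

Let $b=\gamma\Phi_s\theta$. This diffeomorphism lies in the prescribed class. For large $s$, Lemma 4.1 gives
\[
b(M\sm W)\subset V,\qquad z_1:=bc_1b^{-1}\in G_{V_1},\qquad z_2:=b(c_2\phi)b^{-1}\in G_{V_2}.
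\]
Thus $bab^{-1}=z_1z_2$ and $M\sm V\subset bW$. Put
\[
y=f^{-1}z_2^{-1}f,\qquad g=z_1y .
\]
By (2), $g\in G(\overline T)$. By (1), $y$ commutes with $z_2$. Since $fy^{-1}=z_2f$, we obtain
\[
gfg^{-1}a=z_1\,y\,z_2\,f\,z_1^{-1}a=(bab^{-1})\cdot y\,(fz_1^{-1}f^{-1})\,(fc)\,\phi .
\]
By (1)--(3), each of the last four factors is an isotopy supported in $M\sm V$, and hence in $bW$. Their product is therefore $bxb^{-1}$ for some $x\in G_W$. This is (3.1), and Proposition 3.4 completes the proof.\qed

\section{Proofs of Theorem 1.1 and the corollaries}

We recall the usual description of bundles over $\Sigma_g$. Fix a standard system of $2g$ loops, whose complement is a disc. Let $a_1,b_1,\dots,a_g,b_g\in\Diff(M)$, and let $\omega\in G$ lie over $[b_1,a_1]\cdots[b_g,a_g]$. Form the mapping tori of the $a_i,b_i$ over the loops, and use $\omega$ to attach the trivial bundle over the disc.

Every bundle arises in this way, and the isotopy classes of the $a_i,b_i$ give its monodromy. A continuous deformation of the data $(a_i,b_i,\omega)$ does not change the bundle. If $\omega=1$, the bundle is the suspension of a representation and so is flat.

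\begin{proof}[Proof of Theorem 1.1]
Choose the system of loops so that $a_1$ corresponds to the given curve, and deform $a_1$ to the identity. Then $\omega$ lies over $[b_2,a_2]\cdots[b_g,a_g]$. This word is nontrivial because $g\ge2$. By Lemma 2.3(1), a small deformation makes $\omega$ tame.

Theorem 1.3 gives $\omega^{-1}=[b,a]$ with $a\in G$ and $b$ isotopic to $b_1$. First deform $b_1$ to $b$. As $a_1=\id$, this leaves $\omega$ unchanged. Then deform $a_1$ along the isotopy $a$. This replaces $\omega$ by $[b,a]\,\omega=1$.
\end{proof}

\begin{proof}[Proof of Corollary 1.2]
Part (2), and part (1) for $n\ge3$, are special cases of Theorem 1.1.

Let $M$ be an orientable surface. We may take all $a_i,b_i$ equal to the identity, and it suffices to write every element of $\pi_1\Diff(M)_0\subset G$ as a product of two commutators. By \cite{Sm,EE}, $\Diff(M)_0$ is contractible if the genus of $M$ is at least two, and retracts to $SO(3)$ for $M=S^2$ and to the translations for $M=T^2$. For $S^2$ the nontrivial loop is $-1=[i,j]$ in the group of unit quaternions.

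Let $M=\R^2/\mathbb Z^2$. For $v\in\R^2$ let $\tau_v\in G$ be the straight path of translations from $0$ to $v$. After a linear change of coordinates, a given loop is
\[
\tau_{(k,0)}=\tau_{(k,\varepsilon)}\,\tau_{(0,-\varepsilon)},\qquad \varepsilon=1/100 .
\]
Let $f$ be either factor. Put $K=P=S^1\times\{0\}$ and $L=Q=S^1\times\{\frac12\}$, and let $\Phi$ be a flow in the second variable running from $K$ to $L$. Lemma 4.1(1) and Lemma 4.2 hold for these data. The circles $f^iP$, $0\le i\le9$, are pairwise disjoint, and the track of $A$ misses $Q$. So Lemma 2.2 gives (6.1). Also $fQ\cap Q=\emptyset$. Hence Step 4 of Section 6 applies with $\gamma=\theta=\id$ and $B_i=e_i=\emptyset$, and $f$ is a commutator in $G$.
\end{proof}

The sharpness assertions rest on the standard rotation vector obstruction.

\begin{prop}
Let $M=N\times S^1$, and let $\omega\in G$ be the loop of rotations of the second factor. If $k\ne0$, then $\omega^k$ is not a commutator in $G$, and the bundle over the torus with data $(\id,\id,\omega^k)$ is not flat.
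\end{prop}

\begin{proof}
Suppose that $\omega^k=[b,a]$ with $a,b\in G$. The underlying diffeomorphisms commute, so they preserve a probability measure $\nu$. For $f\in G$ preserving $\nu$, let $\rho(f)$ be the $\nu$-average of the winding of the path $u\mapsto f_u(x)$ around $S^1$. Then $\rho$ is a homomorphism to $\R$, so $k=\rho(\omega^k)=0$. A flat structure on the bundle would have holonomy in $\Diff(M)_0$, and would express $\omega^k$ as a commutator.
\end{proof}

\begin{proof}[Proof of Corollary 1.4]
By Lemma 2.3(1) the tame elements form a residual subset of $G$, and by Theorem 1.3 each of them is a commutator in $G$. Given $f\in G$, Baire's theorem provides $h$ such that both $h$ and $h^{-1}f$ are tame. The statements about $\Diff(M)_0$ follow by projection. The last assertion follows from Proposition 7.1.
\end{proof}

\section{Final remarks}

Theorem 1.1 covers many bundles with nontrivial monodromy. Here is one class of examples.

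\begin{cor}
Let $n\ge3$ and $g\ge2$. A bundle over $\Sigma_g$ whose monodromy group has at most $g$ elements is flat. In particular, if $\pi_0\Diff(M)$ is finite, then all bundles with fibre $M$ over surfaces of sufficiently large genus are flat.
\end{cor}

\begin{proof}
We use a pigeonhole argument, as in \cite{DT}. Cut $\Sigma_g$ into a sphere with $g$ pairs of holes. Choose based loops $x_1,\dots,x_g$, surrounding one hole from each pair, so that every product $x_{i+1}\cdots x_j$ with $i<j$ is represented by a simple closed curve. These curves are homologically nontrivial in $\Sigma_g$, hence nonseparating. Two of the $g+1$ products $x_1\cdots x_j$, $0\le j\le g$, have the same monodromy. So one of the curves has trivial monodromy.
\end{proof}

The proof of Theorem 1.1 needs one generator of the surface group to be isotopic to the identity, since $a$ must be trivial near a spine. It says nothing about bundles with injective monodromy. For $n\ge3$, Corollary 1.2(2) shows that any obstruction to their flatness disappears after adding a single handle to the base. Surface fibres with nontrivial monodromy are not treated here.

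Tameness is used to disjoin the spines from their images. We do not know whether every element of $\Diff(M)_0$ is a commutator for all closed $M$ of dimension at least three. By Proposition 7.1, Theorem 1.3 itself cannot hold without some hypothesis on $f$.

\end{document}
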